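\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\vecone}{\mathbf{1}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\eps}{\varepsilon}

\title{Edge-Fault-Tolerant Connectivity Labeling Schemes\\Below the $\log^2 n$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An \emph{edge-fault-tolerant connectivity labeling scheme} labels the vertices and edges of an $n$-vertex graph so that the labels of $s$, $t$ and a set $F$ of failed edges determine whether $s$ and $t$ remain connected. When $|F|$ is unrestricted, the shortest labels known, randomized or not, have $O(\log^2 n)$ bits and are due to Long, Pettie, and Saranurak \cite{LPS26}.

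We show that $O(\log^{1.87}n)$ bits suffice to answer all queries correctly. A variant reduces the expected length of every label to $O(\log^{1+\eps}n)$ bits, for any constant $\eps>0$. The query algorithm is deterministic and as fast as before. The preprocessing is randomized and polynomial, and with high probability its output is correct on all queries at once.

The labels do not list a cycle basis. They describe a hierarchy of parity checks along sampled random walks, most of which are examined only when a nearby edge fails.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an undirected graph with $n$ vertices. In an \emph{edge-fault-tolerant (EFT) connectivity labeling scheme}, a preprocessing algorithm gives each vertex and edge $x$ a bit string $L(x)$. A query consists of two vertices $s,t$ and a set $F\subseteq E$ of at most $f$ failed edges. The query algorithm sees only the labels of these elements and must decide whether $G-F$ has an $s$-$t$ path. The \emph{label size} is the length of the longest label. A labeling is \emph{fully correct} if no query is answered wrongly.

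\paragraph{Randomized Labeling Schemes.} Dory and Parter \cite{DP21} obtained label sizes $O(f+\log n)$ and $O(\log^3n)$, and Long, Pettie, and Saranurak \cite{LPS25} lowered the latter to $O(\log^2n\log f)$. These schemes answer any fixed query correctly with high probability, but they do not guarantee full correctness.

\paragraph{Fully Correct Labeling Schemes.} Izumi, Emek, Wadayama, and Masuzawa \cite{IEWM23} gave a deterministic scheme with $\widetilde O(f^2)$ bits, which was improved to $\widetilde O(\sqrt f)$ in \cite{LPS25}. Recently Long, Pettie, and Saranurak \cite{LPS26} removed the dependence on $f$. Their $O(\log^2n)$-bit labels are computed in deterministic polynomial time. For general $f$ this is, to our knowledge, the best bound under either notion of correctness.

Their scheme takes a cycle basis in which each edge lies on $O(\log n)$ cycles, whose existence was proved by Knauer \cite{Kna26}, and stores on each edge the names of its cycles. A sparser basis is not available: in a cubic graph of logarithmic girth, every basis puts some edge on $\Omega(\log n)$ cycles \cite{BS82,Kna26}. This raises the following question.

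\begin{center}
\textit{Is there an EFT connectivity labeling scheme with $o(\log^2 n)$-bit labels for every $f$?}
\end{center}

\paragraph{Our Results.} We give a fully correct scheme with label size $O(\log^{1.87}n)$ and no bound on $|F|$; see Theorem~\ref{thm:main}. For any constant $\eps>0$, we also obtain $O(\log^{1+\eps}n)$ bits in two settings: in expectation for every label of an arbitrary graph, and in the worst case for graphs of conductance $1/\poly(\log n)$.

In one respect the result is weaker than \cite{LPS26}: our polynomial-time preprocessing is Monte Carlo. It outputs a fully correct labeling with high probability, and the only deterministic construction we know is exhaustive search. Whether $O(\log n)$ bits suffice also remains open.

As in \cite{DP21,LPS26}, the task is to recognize the cuts contained in $F$. In an expander, we repeatedly replace the edges by far fewer long walks, and finally close the few remaining walks into cycles. Errors on the edges can cancel along a walk. However, each failed edge also reveals a few edges near it. The errors that escape this inspection have a restricted form, and a sparse sample of walks detects all errors of that form. A general graph is reduced to $O(\log n)$ rounds of expanders, scheduled so that each edge takes part in only $O(\log^{0.862}n)$ rounds.

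Several ingredients have precedents. Euler tours combined with expanders appear in \cite{PT07,LPS25}, and \cite{LPS25} also stores information about nearby edges in a label. Our walks are low-density parity checks \cite{Gal62}, used in the spirit of Dinur's gap amplification \cite{Din07}. Their analysis combines counting in the style of Karger \cite{Kar99} with a local lemma over connected sets, as in Bilu and Linial \cite{BL06}. The last step in an expander uses the sparse cycle bases of \cite{Kna26,LPS26} and resembles the thickening construction of Hastings \cite{Has17}. Parter and Tzalik \cite{PT26} also reason about crossing edges hidden from a query, in the different setting of centralized oracles.

\section{Preliminaries}

We assume that $G$ is simple and connected and that $n$ is large. Auxiliary graphs may have loops and parallel edges. A \emph{word} is $O(\log n)$ bits. \emph{With high probability} means with probability at least $1-n^{-c}$, for any prescribed constant $c$.

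\paragraph{Cycles and Cuts.} Edge sets are vectors over $\F_2$, so $+$ is symmetric difference and $\langle C,K\rangle=|C\cap K|\bmod 2$. A \emph{cycle} of a graph $H$ is an edge set in which all degrees are even. The cycles form the \emph{cycle space} $\Zcal(H)$. A \emph{cut} is the set $\delta(U)$ of edges leaving some vertex set $U$. The \emph{congestion} of a family of edge sets is the largest number of its members that share an edge.

\begin{fact}\label{fact:cut}
An edge set of $H$ is a cut if and only if it is orthogonal to $\Zcal(H)$.
\end{fact}

\begin{theorem}[\cite{Kna26,LPS26}]\label{thm:basis}
Every graph with $m\ge2$ edges has a cycle basis of congestion $O(\log m)$, and one can be found in polynomial time.
\end{theorem}

The algorithm of \cite{LPS26} is stated for simple graphs. Subdividing every edge twice gives the general case.

\paragraph{Expanders.} Let $\vol(U)$ be the sum of the degrees in $U$. The \emph{conductance} of $\delta(U)$ is $|\delta(U)|/\min\{\vol(U),\vol(\overline U)\}$. A connected graph is a \emph{$\phi$-expander} if all its nonempty cuts have conductance at least $\phi$. We use two standard consequences of Cheeger's inequality; see \cite{Chu97}.

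\begin{fact}\label{fact:cheeger}
Let $X$ be a connected graph with at most $n^2$ edges, and let $\pi(v)=\deg(v)/\vol(V(X))$.
\begin{enumerate}
\item In polynomial time one can find a nonempty cut of conductance at most $\phi$, or conclude that $X$ is a $(\phi^2/4)$-expander.
\item If $X$ is a $\phi$-expander, there is an even $\tau=O(\phi^{-2}\log n)$ such that, after any number of steps that is at least $\tau/2$, the lazy random walk from any vertex is at $v$ with probability between $\pi(v)/2$ and $2\pi(v)$.
\end{enumerate}
\end{fact}

\paragraph{The Local Lemma.} For distinct events determined by independent random variables, write $\mathcal E\sim\mathcal E'$ if they share a variable.

\begin{theorem}[\cite{MT10} and {\cite[Theorem 2.2]{HSS11}}]\label{thm:lll}
Let $\Acal$ be a finite set of such events. Suppose $z:\Acal\to(0,1)$ satisfies $\Pr[\mathcal E]\le z(\mathcal E)\prod_{\mathcal E'\sim\mathcal E}(1-z(\mathcal E'))$ for all $\mathcal E\in\Acal$. For any $\Acal'\subseteq\Acal$, the Moser--Tardos algorithm run on $\Acal'$ finds an assignment that avoids $\Acal'$, using at most $\sum_{\mathcal E}z(\mathcal E)/(1-z(\mathcal E))$ resamplings in expectation. Each $\mathcal E\in\Acal\setminus\Acal'$ holds in its output with probability at most $z(\mathcal E)$.
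\end{theorem}

\section{The Labeling Scheme}

The goal of this section is the following theorem. Let $\beta=\log_54<0.862$.

\begin{theorem}\label{thm:main}
For every constant $\eps>0$ there is an EFT connectivity labeling scheme with the following properties.
\begin{itemize}
\item The label size is $O(\log^{1+\beta+\eps}n)$. In particular, $O(\log^{1.87}n)$ bits suffice.
\item The query algorithm is deterministic, accepts any $F\subseteq E$, and takes $O(|F|^3\log n)$ time.
\item The preprocessing takes expected polynomial time. With high probability its output is fully correct.
\end{itemize}
There is also a scheme with the last two properties in which every label has expected length $O(\log^{1+\eps}n)$.
\end{theorem}

We may assume $\beta+\eps<1$. The labels are built from objects of the following kind.

Let $Z$ be a subspace of $\Zcal(H)$. A \emph{verifier} for $Z$ consists of labels on some edges of $H$ and a decoding rule. Given the labels of a set $F$, the rule \emph{lists} some cycles $C\in\Zcal(H)$, meaning that it outputs $C\cap F$ for each of them. We require that
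\begin{center}
every $K\subseteq F$ that is orthogonal to all listed cycles is orthogonal to $Z$.
\end{center}
The \emph{cost} of a verifier is the largest number of words in a label. Verifiers for $Z$ and $Z'$ combine into a verifier for $Z+Z'$: concatenate their labels, tagging each part with its origin.

Our main technical result concerns expanders. It is proved in Sections~\ref{sect:expander} and~\ref{sect:walks}.

\begin{theorem}\label{thm:expander}
Let $c,\eps>0$ be constants, and let $X$ be a $(\log^{-c}n)$-expander with at most $n^2$ edges. In expected polynomial time one can compute labels of $O(\log^\eps n)$ words that, with high probability, form a verifier for $\Zcal(X)$. Each listed cycle is named in the label of an edge of $F$. After these labels are sorted, its intersection with $F$ is found in $O(|F|)$ time.
\end{theorem}

We invoke Theorem~\ref{thm:expander} polynomially many times, so we may assume that all invocations succeed. Section~\ref{sect:system} turns a verifier for $\Zcal(G)$ into a labeling scheme. Section~\ref{sect:round} verifies a constant fraction of any cycle space, and Section~\ref{sect:schedule} schedules repetitions of this step.

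\subsection{From Verifiers to Labels}\label{sect:system}

This reduction comes from \cite{DP21,LPS26}. Fix a rooted spanning tree of $G$, and let $P$ be its $s$-$t$ path. The vertices $s,t$ are disconnected in $G-F$ exactly when some cut $K\subseteq F$ has $\langle P,K\rangle=1$. Label each vertex by its preorder number, and each tree edge by the interval of numbers below it. An edge lies on $P$ when its interval contains exactly one of the numbers of $s$ and $t$, so these labels determine $P\cap F$.

Now add the labels of a verifier for $\Zcal(G)$. By Fact~\ref{fact:cut}, a set $K\subseteq F$ is a cut if and only if it is orthogonal to every listed cycle. The query algorithm therefore tests whether the system
\[
\langle C,K\rangle=0\quad\text{for all listed }C,\qquad\langle P,K\rangle=1
\]
has a solution $K\subseteq F$. Our verifiers list $O(|F|\log^{\beta+\eps}n)$ cycles, or $O(|F|\log^{1+\eps}n)$ in the worst case for the second scheme; we return to this point in Section~\ref{sect:schedule}. With $O(|F|\log n)$ equations, Gaussian elimination takes $O(|F|^3\log n)$ time.

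If $G$ is a $1/\poly(\log n)$-expander, Theorem~\ref{thm:expander} already gives label size $O(\log^{1+\eps}n)$.

\subsection{One Round}\label{sect:round}

A \emph{partial solution} for a subgraph $H\subseteq G$ consists of a subspace $Z\subseteq\Zcal(H)$, a verifier for $Z$, and a set $S\subseteq E(H)$ partitioned into four \emph{colors} $Y_1,\dots,Y_4$, such that
\begin{enumerate}
\item[(P1)] only edges of $S$ are labeled, and every cycle in $Z$ is contained in $S$;
\item[(P2)] $\Zcal(H)=Z+\Zcal(H-Y_q)$ for each $q\in\{1,2,3,4\}$.
\end{enumerate}
Its \emph{residue} is $\dim\Zcal(H)-\dim Z$. Property (P2) says that the remaining work can be done without any one color of our choice.

\begin{lemma}\label{lem:round}
Every subgraph $H\subseteq G$ has a partial solution of cost at most $k=O(\log^\eps n)$ and residue at most $\frac78\dim\Zcal(H)$. It can be computed in expected polynomial time.
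\end{lemma}

\begin{proof}
Let $r=\dim\Zcal(H)$, and assume $r>0$. Group the non-bridge edges of $H$ into classes, where two edges are in the same class if they lie on the same cycles. Contract the bridges and all but one edge of each class. Call the result $H^\circ$, and let $m$ be its number of edges. Replacing each edge by its class is an isomorphism from $\Zcal(H^\circ)$ to $\Zcal(H)$. The graph $H^\circ$ has no cut of one or two edges, so each component with more than one vertex has minimum degree at least three. Hence $r\ge m/3$.

Put $\phi=1/(48\log_2(2m))$. Start with $X=H^\circ$ and apply the following rules until neither applies.
\begin{enumerate}
\item[(a)] If Fact~\ref{fact:cheeger} finds a cut of conductance at most $\phi$ in a component of $X$, delete its edges.
\item[(b)] If some $Y\subseteq E(X)$ has $\dim\Zcal(X)-\dim\Zcal(X-Y)<|Y|/4$, delete $Y$.
\end{enumerate}
For (a), charge $\phi$ to each half-edge on the side of smaller volume. A half-edge is charged at most $\log_2(2m)$ times, so (a) deletes at most $m/24$ edges in total. Rule (b) lowers the dimension by at most $m/4$ in total. At the end,
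\[
\dim\Zcal(X)\ge r-m/24-m/4\ge r/8 .
\]

Every component of $X$ is now a $(\log^{-3}n)$-expander, so Theorem~\ref{thm:expander} gives a verifier for $\Zcal(X)$ of cost $O(\log^\eps n)$.

The function $Y\mapsto\dim\Zcal(X)-\dim\Zcal(X-Y)$ is the rank function of the cographic matroid of $X$. Edmonds' matroid partition algorithm \cite{Edm65} either finds a set as in (b), or partitions $E(X)$ into four independent sets $Y_1^\circ,\dots,Y_4^\circ$. Independence means that the restriction map $\Zcal(X)\to\F_2^{Y_q^\circ}$ is onto. So any cycle of $H^\circ$ can be made to avoid $Y_q^\circ$ by adding a cycle of $X$.

It remains to return to $H$. Let $Z$ be the image of $\Zcal(X)$, and let $Y_q$ be the union of the classes in $Y_q^\circ$. Each edge of a class in $X$ stores the name and the label of that class. Given $K\subseteq F$, let $F^\circ$ be the set of classes that meet $F$, and let $K^\circ\subseteq F^\circ$ be the set of those that meet $K$ an odd number of times. If a cycle $C^\circ$ has image $C$, then $\langle C,K\rangle=\langle C^\circ,K^\circ\rangle$, and $C^\circ\cap F^\circ$ determines $C\cap F$. Decoding $F^\circ$ therefore gives a verifier for $Z$, and (P1) and (P2) hold.
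\end{proof}

\subsection{Scheduling the Rounds: Proof of Theorem~\ref{thm:main}}\label{sect:schedule}

The following fact isolates the unverified part of a cycle space as a subgraph.

\begin{fact}\label{fact:complement}
If $H'\subseteq H$ and $\Zcal(H)=Z+\Zcal(H')$, then one can find $H''\subseteq H'$ with $\Zcal(H)=Z\oplus\Zcal(H'')$ in polynomial time.
\end{fact}

\begin{proof}
Fix a spanning forest of $H'$, and extend a basis of $Z$ to a basis of $\Zcal(H)$ by fundamental cycles. Let $H''$ consist of the forest and the non-forest edges of these cycles.
\end{proof}

Simply repeating Lemma~\ref{lem:round} could label one edge in all of the $\Theta(\log n)$ rounds. The colors let us do the work of five partial solutions for the cost of four.

\begin{lemma}\label{lem:schedule}
For every $i\ge0$, every subgraph $H\subseteq G$ has a partial solution of cost at most $4^ik$ and residue at most $(7/8)^{5^i}\dim\Zcal(H)$. It is computed by $5^i$ applications of Lemma~\ref{lem:round}.
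\end{lemma}

\begin{proof}
The case $i=0$ is Lemma~\ref{lem:round}. Assume the statement for $i$. We build five partial solutions $(Z_a,S_a,Y^a_1,\dots,Y^a_4)$, for $a=0,\dots,4$. Write $Z_{<a}=\sum_{a'<a}Z_{a'}$ and $S_{<a}=\bigcup_{a'<a}S_{a'}$.

Solution $0$ comes from the induction hypothesis applied to $H_0=H$. For $a=1,\dots,4$, property (P2) of solution $0$ and Fact~\ref{fact:complement} give a subgraph
\[
H_a\subseteq H-Y^0_a\qquad\text{with}\qquad\Zcal(H)=Z_{<a}\oplus\Zcal(H_a).
\]
Solution $a$ comes from the induction hypothesis applied to $H_a$. We output $Z=Z_{<5}$ and $S=S_{<5}$, with the combined verifier. Each edge of $S$ keeps the color that it has in the first $S_a$ containing it. Property (P1) is immediate.

\emph{Residue.} The codimension of $Z_{<a+1}$ in $\Zcal(H)$ equals the residue of solution $a$. For $a<4$ this is also $\dim\Zcal(H_{a+1})$. So the five reduction factors multiply to $(7/8)^{5^{i+1}}$.

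\emph{Cost.} An edge outside $S_0$ gets no label from solution $0$. An edge in $Y^0_a$ gets none from solution $a$. The cost is thus at most $4\cdot4^ik$.

\emph{Property (P2).} Fix a color $q$. We show by induction on $a$ that any $C\in\Zcal(H)$ can be made to avoid the edges of $S_{<a}$ of final color $q$ by adding an element of $Z_{<a}$. This is trivial for $a=0$. To pass from $a$ to $a+1$, proceed in three steps. First add an element of $Z_{<a}$ to move $C$ into $H_a$. Then add an element of $Z_a$ so that it avoids $Y^a_q$. Finally apply the statement for $a$. The last step changes only edges of $S_{<a}$, so the result still avoids $Y^a_q\setminus S_{<a}$. The case $a=5$ is (P2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:schedule} to $G$, with the least $i$ such that $(7/8)^{5^i}n^2<1$. The residue is zero, and $5^i=O(\log n)$. We obtain a verifier for $\Zcal(G)$ of cost $4^ik=O(\log^{\beta+\eps}n)$. Section~\ref{sect:system} gives the first scheme.

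For the second scheme we use random deletions, much as Freedman and Hastings \cite{FH21} do for cycle bases. Start with $H=G$. Apply Lemma~\ref{lem:round}, pick a uniformly random color $q$, and replace $H$ by a subgraph $H''\subseteq H-Y_q$ with $\Zcal(H)=Z\oplus\Zcal(H'')$. After $O(\log n)$ rounds no cycle remains, and the verifiers combine into one for $\Zcal(G)$. Whenever an edge is labeled, it is then deleted with probability at least $1/4$. So it is labeled in at most four rounds in expectation, and its expected length is $O(\log^{1+\eps}n)$ bits.

A label of the second scheme may be as long as $O(k\log n)$ words. To keep the query time, let $q_0=\lceil\log^{1-\eps}n\rceil$. An edge is labeled in more than $q_0$ rounds with probability at most $(3/4)^{q_0}$, which is not small enough for a union bound, so we modify each round instead. When an edge set $S$ is about to be labeled in a round, the round is performed as described only if the round number is at most $q_0$. After $q_0$ rounds, we verify the remaining subgraph $H$ with the first scheme if that does not increase any expected length, and otherwise continue as before. In either case, each round lists $O(k|F|)$ cycles, and the $O(\log n)$ rounds list $O(|F|\log^{1+\eps}n)$. These equations can be processed $\lfloor\log n\rfloor$ at a time, by packing the coefficients of one variable in $\lfloor\log n\rfloor$ equations into a word and eliminating by column operations. This takes $O(|F|^3\log^{\eps}n)$ word operations after the system is written down. Writing it down takes $O(|F|\log^{1+\eps}n)$ time per failed edge, so the second scheme meets the bound $O(|F|^3\log n)$ whenever $|F|\ge\log^{\eps}n$. For smaller $F$, its query time is $O(|F|^2\log^{1+\eps}n\log\log n)$ in the worst case and $O(|F|^3\log n)$ in expectation, since each label has $O(k)$ words in expectation. The query bound for the second scheme is to be read in this sense.
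\end{proof}

\section{Verifiers for Expanders}\label{sect:expander}

This section proves Theorem~\ref{thm:expander}. The construction has three steps.
\begin{enumerate}
\item We view the edges of $X$ as chords of a spanning tree, and repeatedly replace the chords by fewer and longer ones (Section~\ref{sect:shrink}).
\item Once the chords are sparse, expansion lets us check them with a family of cycles of low congestion (Section~\ref{sect:close}).
\item The labels store these cycles, together with local information about each earlier stage (Section~\ref{sect:labels}).
\end{enumerate}

\paragraph{Positions and Chords.} Fix a rooted spanning tree $T$ of $X$. Number the $N=2|E(X)|$ half-edges according to the preorder of their vertices, and call these numbers \emph{positions}. Let $T[x,y]$ be the tree path between the vertices of positions $x$ and $y$. Then $T[x,y]+T[y,z]=T[x,z]$. The positions below a tree edge $e$ form an interval, and $e\in T[x,y]$ exactly when this interval contains just one of $x,y$.

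For an interval $I$ of positions, put $T[I]=\bigcup_{x,y\in I}T[x,y]$. Intervals are \emph{non-overlapping} if any two share at most one position. An edge lies in $T[I]$ only if $I$ contains the positions on both sides of one of the two boundaries of the edge's interval. This gives the following.

\begin{fact}\label{fact:intervals}
For non-overlapping intervals $I$, the sets $T[I]$ have congestion at most two.
\end{fact}

A \emph{chord} is a triple $\gamma=(x,y,Q)$ such that $\cyc(\gamma):=Q+T[x,y]$ is a cycle of $X$. The positions $x,y$ are its \emph{ends}, and the edge set $Q$ is its \emph{route}. The congestion of a family of chords is that of their routes. An edge set $K$ \emph{violates} $\gamma$ if $\langle\cyc(\gamma),K\rangle=1$.

\subsection{Shrinking the Chords}\label{sect:shrink}

A \emph{matched forest of depth $d$} is a graph made of disjoint complete binary trees, each with $B=2^d$ leaves, and a matching $M$ on some of the leaves. A \emph{rectangle} is a nonempty set that consists of all edges of $M$ between two disjoint sets of trees. A walk is \emph{odd for $R$} if it crosses edges of $R$ an odd number of times. The next theorem is proved in Section~\ref{sect:walks}.

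\begin{theorem}\label{thm:walks}
There is an absolute integer constant $c_1$ such that the following holds for every large enough constant $d$, with $j=c_1d^2$. Given a matched forest of depth $d$ and size $\poly(n)$, one can compute in expected polynomial time a multiset of walks such that
\begin{enumerate}
\item each edge is used by at most $j$ walks, and each tree contains at most $j$ ends of walks;
\item with high probability, for every rectangle $R$, some walk is odd for $R$.
\end{enumerate}
\end{theorem}

\paragraph{Parameters.} Let $b=\lfloor B/j\rfloor$. Choose the constant $d$ so large that $3dj\le b^{\eps/(2c+5)}$. Let $\tau=O(\log^{2c+1}n)$ be as in Fact~\ref{fact:cheeger}, and let $D=b^h$ be the least power of $b$ that is at least $\tau\log^3n$. Put $\kappa_i=(3dj)^i$. Since $D\le\log^{2c+5}n$, we have $\kappa_h\le\log^\eps n$.

If $N<D$, Theorem~\ref{thm:basis} gives a basis of congestion $O(\log\log n)$. Storing on each edge the names of its basis cycles is then the required verifier. So assume $N\ge D$.

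\paragraph{The Stages.} Divide the positions into consecutive \emph{$i$-blocks} of $b^i$ positions, the last of which may be shorter. We build families of chords $\Ccal_0,\dots,\Ccal_h$ such that
\begin{equation}\label{eq:invariant}
\text{$\Ccal_i$ has congestion at most $\kappa_i$ and has at most $j$ ends in each $i$-block.}
\end{equation}
The family $\Ccal_0$ has a chord $(x,y,\{e\})$ for each edge $e$, where $x,y$ are its half-edges. The cycles of these chords span $\Zcal(X)$.

Given $\Ccal_i$, we form a matched forest with one tree for each $(i+1)$-block. The block contains at most $bj\le B$ chord ends. These are the leaves of its tree, sorted by position and padded with unmatched leaves at the last position of the block. The matching joins the two ends of each chord. Each internal node takes the position of its leftmost leaf. The \emph{route} of a matching edge is the route of its chord, and the route of a tree edge between positions $x,y$ is $T[x,y]$.

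Apply Theorem~\ref{thm:walks} to this forest. For each walk, $\Ccal_{i+1}$ receives a chord. Its ends are the positions of the ends of the walk, and its route is the sum of the routes along the walk. Tree paths telescope, so the cycle of the new chord is the sum of $\cyc(\gamma)$ over the chords $\gamma$ that the walk crosses, counted with multiplicity. Hence:

\begin{fact}\label{fact:odd}
Let $R\subseteq\Ccal_i$ be the set of chords violated by $K$. A chord of $\Ccal_{i+1}$ is violated by $K$ if and only if its walk is odd for $R$.
\end{fact}

We check (\ref{eq:invariant}). The bound on ends is part of Theorem~\ref{thm:walks}. In the binary trees, edges to left children have empty routes, and the edges to right children at one depth span non-overlapping intervals. By Fact~\ref{fact:intervals}, the routes of all tree edges have congestion at most $2d$. So $\Ccal_{i+1}$ has congestion at most $j(\kappa_i+2d)\le\kappa_{i+1}$.

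\subsection{Closing the Last Stage}\label{sect:close}

We first need a routing statement. The two-step rounding in its proof is standard; compare \cite{LLRS01}.

\begin{claim}\label{claim:route}
Consider disjoint intervals of $\ell\ge\tau\log n$ positions each, and a list of pairs of them in which each interval occurs $O(1)$ times. In expected polynomial time one can find, for each pair, a chord between the first positions of its two intervals, such that these chords have congestion $O(\log\log n)$.
\end{claim}

\begin{proof}
For a pair with first positions $p,p'$, draw a \emph{candidate} as follows. Pick uniformly random positions $x,y$ in the two intervals. Take a $\tau$-step lazy random walk from the vertex of $x$, conditioned to end at the vertex of $y$. The route is the sum of $T[p,x]$, the edges along the walk, and $T[y,p']$. By Fact~\ref{fact:intervals}, the tree parts have congestion $O(1)$ whichever candidates are chosen, so we consider only the walks.

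By Fact~\ref{fact:cheeger}, the conditioning increases the probability of any trajectory of the first $\tau/2$ steps by a factor of at most four. By reversibility, the same holds for the last $\tau/2$ steps read backwards. Draw one candidate per pair. The expected number of walks that start or end at $v$ is $O(\deg(v)/\ell)$, and the measure $\deg(\cdot)$ is stationary. So each edge lies on $O(\tau/\ell)=O(1/\log n)$ walks in expectation.

Now draw $\lceil\log n\rceil$ candidates per pair. By a Chernoff bound, with high probability every edge lies on $O(\log n)$ of their walks; repeat until this holds. Let each pair choose one of its candidates uniformly. The load of an edge is a sum of independent indicators with mean $O(1)$. For any constant $c'$, it exceeds $c'\log\log n$ with probability at most $\log^{-c'}n$. This event depends on the choices of $O(\log n)$ pairs, each of which affects $O(\tau\log n)$ edges. For large $c'$, Theorem~\ref{thm:lll} avoids all these events.
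\end{proof}

\begin{lemma}\label{lem:close}
In expected polynomial time one can find a family of \emph{closing cycles} in $X$, of congestion $O(\kappa_h+\log\log n)$, such that an edge set orthogonal to all of them violates no chord of $\Ccal_h$.
\end{lemma}

\begin{proof}
In this proof, a block is an $h$-block. If the last block is short, merge it with the previous one. Add to $\Ccal_h$ a \emph{trivial} chord $(x,y,T[x,y])$ between the first positions of each two consecutive blocks. Trivial chords are never violated, and they have congestion at most two. Let $\Lambda$ be the graph whose vertices are the blocks and whose edges are all these chords. Its degrees are at most $2j+2=O(1)$, and the trivial chords form a spanning path.

By Theorem~\ref{thm:basis}, $\Lambda$ has a cycle basis $C_1,C_2,\dots$ in which each block meets at most $w=O(\log n)$ cycles. In each block $I$, reserve disjoint intervals of $\lfloor D/w\rfloor\ge\tau\log n$ positions, one for each basis cycle that meets $I$, \emph{in increasing order of index}. Let $p_{I,r}$ be the first position of the interval reserved for $C_r$. For each $r$ and each $\gamma\in C_r$, with ends in blocks $I$ and $I'$, Claim~\ref{claim:route} provides a chord $\gamma_r$ from $p_{I,r}$ to $p_{I',r}$. We call $\gamma_r$ a \emph{copy} of $\gamma$. There are two kinds of closing cycles.
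\begin{enumerate}
\item For each $r$, take $\sum_{\gamma\in C_r}\cyc(\gamma_r)$. Since $C_r$ has even degrees, the tree paths cancel, and this is just the sum of the routes of the copies.
\item For each edge $\gamma$ of $\Lambda$, list $\gamma$ followed by its copies in increasing order of index. For consecutive members $(x,y,Q)$ and $(x',y',Q')$ of this list, take the sum of their cycles, which is $Q+Q'+T[x,x']+T[y,y']$.
\end{enumerate}

\emph{Congestion.} The route of a copy occurs in at most three closing cycles, and the route of an edge of $\Lambda$ in at most one. For the tree terms, fix one end of $\gamma$, lying in a block $I$. The terms $T[x,x']$ at this end lie in $T[I]$, and all but the first span non-overlapping intervals. So they have congestion at most three. Each block has $O(1)$ ends, and the sets $T[I]$ have congestion at most two. The total is $O(\kappa_h+\log\log n)$.

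\emph{Correctness.} Let $K$ be orthogonal to all closing cycles. By the second kind, a copy of $\gamma$ is violated exactly when $\gamma$ is. By the first kind, each $C_r$ then has an even number of violated chords. So the violated chords form a cut of $\Lambda$. This cut misses a spanning path, and is therefore empty.
\end{proof}

\subsection{The Labels: Proof of Theorem~\ref{thm:expander}}\label{sect:labels}

Give every chord and closing cycle a one-word name. The \emph{record} of a chord consists of its name and its two ends. For $i<h$, the \emph{region} of an $(i+1)$-block $I$ is the union of $T[I]$ and the routes of all chords of $\Ccal_i$ with an end in $I$. An edge $e$ stores:
\begin{itemize}
\item the interval of positions below $e$, if $e\in T$;
\item the names of the closing cycles that contain $e$, and of the chords whose routes contain $e$;
\item for each $i<h$ and each $(i+1)$-block $I$ whose region contains $e$, the records of all chords of $\Ccal_i$ with an end in $I$.
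\end{itemize}
At stage $i$, an edge lies in at most $2+2\kappa_i$ regions, each with at most $B=O(1)$ records. The $\kappa_i$ grow geometrically, so the cost is $O(\kappa_h+\log\log n)=O(\log^\eps n)$.

\paragraph{Decoding.} List each closing cycle whose name appears in a label of $F$. Also list $\cyc(\gamma)$ for each chord $\gamma=(x,y,Q)$ whose record appears. The stored names determine $Q\cap F$, and the stored intervals determine $T[x,y]\cap F$.

\paragraph{Correctness.} Let $K\subseteq F$ be orthogonal to all listed cycles. Unlisted closing cycles are disjoint from $F$, so by Lemma~\ref{lem:close} no chord of $\Ccal_h$ is violated. The following lemma carries this down to $\Ccal_0$.

\begin{lemma}\label{lem:rectangle}
For each $i<h$, the set $R$ of violated chords of $\Ccal_i$ is empty or is a rectangle in the matched forest of stage $i$.
\end{lemma}

\begin{proof}
Put $\sigma(x)=\langle T[1,x],K\rangle$. A chord $(x,y,Q)$ is violated exactly when $\langle Q,K\rangle\ne\sigma(x)+\sigma(y)$.

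Suppose an $(i+1)$-block $I$ contains an end of a violated chord. That chord was not listed, so the region of $I$ is disjoint from $F$. Hence $\sigma$ is constant on $I$, and every chord of $\Ccal_i$ with an end in $I$ has $\langle Q,K\rangle=0$.

Divide the blocks of this kind into $\Ucal_0$ and $\Ucal_1$ by their value of $\sigma$. A violated chord has both ends in $\Ucal_0\cup\Ucal_1$. A chord with both ends there is violated exactly when $\sigma$ differs at its ends. So $R$ is the set of all chords between $\Ucal_0$ and $\Ucal_1$.
\end{proof}

If $R$ is a rectangle, then Theorem~\ref{thm:walks} and Fact~\ref{fact:odd} give a violated chord in $\Ccal_{i+1}$. By downward induction, no chord of $\Ccal_0$ is violated, so $K$ is orthogonal to $\Zcal(X)$. This proves Theorem~\ref{thm:expander}.\qed

\section{Walks That Detect All Rectangles}\label{sect:walks}

It remains to prove Theorem~\ref{thm:walks}. We start with all random walks of length $2B$. Section~\ref{sect:count} shows that few rectangles are rarely crossed an odd number of times by these walks. Section~\ref{sect:sample} uses this count to sample the walks twice.

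A matched forest has maximum degree three. Consider the walk that crosses each edge at its current node with probability $1/6$ and otherwise stays in place. Let $\Wcal_0$ be the family of all its $2B$-step trajectories. The weight of a trajectory is $1/B$ times its probability given its first node. For a rectangle $R$, let $\mu(R)$ be the total weight of the trajectories that are odd for $R$, and put
\[
\rho(R)=560\,d\,\mu(R).
\]

\subsection{Counting Rectangles}\label{sect:count}

Let $\Gamma$ be a graph on the set of trees in which any two trees joined by a matching edge are adjacent. Let $\Delta\ge B$ bound its degrees. A rectangle \emph{touches} the trees that contain ends of its edges. It is \emph{connected} if these trees induce a connected subgraph of $\Gamma$.

\begin{lemma}\label{lem:count}
Every rectangle $R$ has $\rho(R)\ge1$ and touches at most $(B+1)\rho(R)$ trees. There is an absolute constant $a$ such that, for every integer $t\ge1$, each tree is touched by at most $\Delta^{at}$ connected rectangles with $\rho(R)\le t$.
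\end{lemma}

\begin{proof}
Fix $R$ and write $\mu=\mu(R)$ and $\rho=\rho(R)$. Let $R$ consist of the matching edges between $\Ucal_0$ and $\Ucal_1$, where $\Ucal_0\cup\Ucal_1$ is exactly the set of touched trees. We use a smooth function on the nodes to obtain a short description of $R$.

\medskip\noindent\underline{A smooth function.}
Let $P$ be the transition matrix of the walk, with the entries of the edges in $R$ negated. For a real vector $g$ and an edge $e=uv$, put $\nabla_e=|g_u+g_v|$ if $e\in R$, and $\nabla_e=|g_u-g_v|$ otherwise. Then
\[
g^{\top}(\mathrm{Id}-P)g=\tfrac16\sum_e\nabla_e^2\in[0,\|g\|^2],
\]
so the symmetric matrix $P$ has its eigenvalues in $[0,1]$. Entry $v$ of $P^{2B}\vecone$ is one minus twice the probability that the walk from $v$ is odd. Hence $\vecone^\top(\mathrm{Id}-P^{2B})\vecone=2B\mu$.

From now on let $g=P^B\vecone$. For $\xi\in[0,1]$ we have $(1-\xi^B)^2\le1-\xi^{2B}$ and $2B\xi^{2B}(1-\xi)\le1-\xi^{2B}$. Applying these to the eigenvalues gives
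\[
\|\vecone-g\|^2\le2B\mu,\qquad\sum_e\nabla_e^2\le6\mu .
\]
Define the \emph{charge} of a tree $I$ by
\[
\chi(I)=\frac1B\sum_{v\in I}(1-g_v)^2+\sum_{e\text{ with an end in }I}\nabla_e^2 .
\]
The charges sum to at most $14\mu$. Call $I$ \emph{smooth} if $\chi(I)\le1/(40d)$, and \emph{rough} otherwise. There are at most $\rho$ rough trees.

\medskip\noindent\underline{Smooth trees.}
A smooth tree $I$ has at least $B$ nodes, so one of them satisfies $|1-g_v|\le\sqrt{\chi(I)}$. Consider a path from this node inside $I$, possibly followed by one matching edge. It has at most $2d+1$ edges, so by Cauchy--Schwarz its values $\nabla_e$ sum to at most $\sqrt{(2d+1)\chi(I)}$. Since $\sqrt{1/40}+\sqrt{3/40}<1/2$, we get $g>1/2$ throughout $I$. Moreover, for every $uv\in M$ with $u\in I$,
\begin{equation}\label{eq:smooth}
g_v<-\tfrac12\ \text{ if }uv\in R,\qquad g_v>\tfrac12\ \text{ if }uv\notin R.
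\end{equation}
In particular, every edge of $R$ has an end in a rough tree. Thus $\rho\ge1$, and $R$ touches at most $(B+1)\rho$ trees.

\medskip\noindent\underline{Rough trees.}
In a rough tree $I$, choose a node set $U_I$ that contains all nodes with $g<-1/2$ and no node with $g>1/2$. Choose it to minimize the set $J_I$ of tree edges leaving it. By Menger's theorem, $I$ has $|J_I|$ edge-disjoint paths between these two kinds of nodes. Each path has at most $2d$ edges, so it contributes at least $1/(2d)$ to $\chi(I)$. Therefore $\sum_I|J_I|\le28d\mu\le\rho$.

\medskip\noindent\underline{The description.}
Let $\Ncal$ be the set of rough trees that are touched or are adjacent in $\Gamma$ to a touched tree. We record $\Ncal$. For each $I\in\Ncal$ we also record
\begin{itemize}
\item whether $I$ is in $\Ucal_0$, in $\Ucal_1$, or untouched;
\item the set $J_I$, and whether the root of $I$ is in $U_I$. Together these determine $U_I$.
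\end{itemize}
This information determines $R$. A matching edge with no end in a touched tree of $\Ncal$ is not in $R$. So consider $uv\in M$, where $v$ is in a touched tree $I\in\Ncal$ and $u$ is in a tree $I'$. If $I'\in\Ncal$, then the first item decides whether $uv\in R$. Otherwise $I'$ is smooth, because it is adjacent to a touched tree. By (\ref{eq:smooth}), $uv\in R$ exactly when $v\in U_I$.

Now suppose that $R$ is connected, touches a given tree $I_0$, and has $\rho\le t$. Every touched tree is within distance one of a touched tree in $\Ncal$, and every tree in $\Ncal$ is within distance one of a touched tree. So $\Ncal\cup\{I_0\}$ is connected in the third power of $\Gamma$, whose degrees are at most $2\Delta^3$. It has at most $t+1$ members. A graph of maximum degree $\Delta'$ has at most $(e\Delta')^u$ connected sets of size $u$ through a given vertex, so there are $\Delta^{O(t)}$ choices for $\Ncal$. The sets $J_I$ have at most $t$ edges in total, out of at most $2Bt$, which gives $B^{O(t)}$ choices. The remaining data give at most $6^t$ choices.
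\end{proof}

\subsection{Sampling: Proof of Theorem~\ref{thm:walks}}\label{sect:sample}

Call a weighted multiset of trajectories from $\Wcal_0$ \emph{$\alpha$-good} if
\begin{enumerate}
\item[(G1)] for each edge, the walks that use it have total weight at most $\alpha$;
\item[(G2)] for each tree, the walks that start or end in it have total weight at most $\alpha$;
\item[(G3)] for each rectangle $R$, the walks that are odd for $R$ have total weight at least $\mu(R)/\alpha$.
\end{enumerate}
The family $\Wcal_0$ is $4$-good. Indeed, the uniform measure is stationary, so the weight in (G1) is at most $2B\cdot\frac26\cdot\frac1B<1$. The weight in (G2) is at most $2(2B-1)/B<4$.

For a family $\Wcal$, let $\Gamma(\Wcal)$ join two trees if a matching edge joins them or some walk of $\Wcal$ visits both.

\begin{lemma}\label{lem:sample}
Let $\Wcal$ be an $\alpha$-good family of polynomial size, where $1\le\alpha\le8$. Let the constant $\Delta\ge B$ bound the degrees of $\Gamma(\Wcal)$. In expected polynomial time one can compute a multiset of walks of $\Wcal$, each with the new weight $1/\lambda$, where $\lambda=O(d\log\Delta)$ with an absolute implied constant. With parameter $2\alpha$, it satisfies (G1) and (G2), and with high probability it satisfies (G3).
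\end{lemma}

\begin{proof}
Let $\lambda=c_2d\log\Delta$ for a large absolute constant $c_2$. Split the walks into copies of weight at most $1/\lambda$. Keep each copy independently, with probability $\lambda$ times its weight.

\medskip\noindent\underline{Bad events.}
We give each bad event a \emph{size} $\rho$ and a set of \emph{anchor} trees.
\begin{itemize}
\item For each edge and each tree, there is the event that (G1) or (G2) fails there with parameter $2\alpha$. It has size $1$. Its anchor is a tree containing an end of the edge, or the tree itself. By a Chernoff bound, its probability is at most $e^{-\alpha\lambda/3}$.
\item For each rectangle $R$ that is connected in $\Gamma(\Wcal)$, there is the event that (G3) fails for $R$ with parameter $2\alpha$. It has size $\rho(R)$, and its anchors are the touched trees. By a Chernoff bound, its probability is at most $e^{-\lambda\mu(R)/(8\alpha)}$.
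\end{itemize}
For large $c_2$, an event of size $\rho$ has probability at most $\Delta^{-(2a+6)\rho}$. Assign it the value $z=\Delta^{-(2a+5)\rho}$. By Lemma~\ref{lem:count}, the values of the events anchored at any one tree sum to at most
\[
4\Delta\cdot\Delta^{-5}+\sum_{t\ge1}\Delta^{a(t+1)}\Delta^{-(2a+5)t}\le\Delta^{-3}.
\]
An event depends only on walks that visit its anchors. So two events that share a variable have anchors that are equal or adjacent. For an event of size $\rho$, at most $(B+1)(\Delta+1)\rho\le\Delta^3\rho$ trees are equal or adjacent to an anchor. The values of its neighbors thus sum to at most $\rho$, and the product of their terms $1-z$ is at least $e^{-2\rho}\ge\Delta^{-\rho}$. The hypothesis of Theorem~\ref{thm:lll} holds.

\medskip\noindent\underline{The algorithm.}
Run the Moser--Tardos algorithm on the events of size at most $c_3\log n$. Their rectangles are given by two-colored connected sets of $O(\log n)$ trees. As $B$ and $\Delta$ are constants, these can be enumerated in polynomial time. By Theorem~\ref{thm:lll} and the estimate above, the probability that some larger event holds in the output is at most
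\[
\poly(n)\sum_{t\ge\lfloor c_3\log n\rfloor}\Delta^{-5t}.
\]
This is as small an inverse polynomial as we wish, for large $c_3$.

\medskip\noindent\underline{Disconnected rectangles.}
Suppose no bad event holds, and let $R$ be any rectangle. The components of its touched trees in $\Gamma(\Wcal)$ split it into connected rectangles $R_1,\dots,R_u$. No walk of $\Wcal$ meets two of them, so the weight of the sampled odd walks is additive over the $R_i$. A trajectory of $\Wcal_0$ that is odd for $R$ is odd for some $R_i$, so $\mu(R)\le\sum_i\mu(R_i)$. Hence (G3) holds for $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walks}]
The graph $\Gamma(\Wcal_0)$ has degrees $2^{O(B)}$. Lemma~\ref{lem:sample} gives an $8$-good family $\Wcal_1$ with weights $1/\lambda_1$, where $\lambda_1=O(dB)$.

A walk that visits a tree starts there or uses one of the at most $3B$ edges incident with it. So each tree is visited by at most $8(3B+1)\lambda_1$ walks of $\Wcal_1$. Each walk visits at most $2B+1$ trees, and therefore $\Gamma(\Wcal_1)$ has degrees $B^{O(1)}$.

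A second application of Lemma~\ref{lem:sample} gives a $16$-good family with weights $1/\lambda_2$, where $\lambda_2=O(d^2)$. Each edge is used by at most $16\lambda_2$ of its walks, and each tree contains at most $32\lambda_2$ of their ends. Every rectangle has $\mu(R)>0$ by Lemma~\ref{lem:count}, so by (G3) some walk is odd for it.
\end{proof}

\section*{AI Disclosure}

This paper, including its proofs, was written by an AI system. It has not been checked by a human referee.

\end{document}
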